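\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=false]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\dirac}{\boldsymbol{\delta}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\dive}{div}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Slow impact of undamped elastic bodies]{Hertz's and Rayleigh's laws for the slow impact of undamped elastic bodies}
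\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The direct frictionless collision of two three-dimensional linearly elastic bodies is studied in the limit of small impact speed $\eps$. No damping is present, the materials may be anisotropic, and the bodies first touch at a nondegenerate point. It is proved that the motion obeys Hertz's quasistatic law of impact, and that the coefficient of restitution equals $1-\eps\mc L(\tau_\eps)+o(\eps)$, in agreement with a prediction of Rayleigh. Here $\tau_\eps$ is Hertz's contact time and $\mc L$ is an explicit almost periodic function determined by the normal modes. The estimates hold for every weak solution of the normal compliance model, uniformly as the compliance vanishes, and for sufficiently regular solutions of the Signorini problem.
\end{abstract}

\maketitle

{\small
\noindent{\bf Keywords:} Hertzian impact, elastodynamics, unilateral contact, quasistatic limit, coefficient of restitution, relative energy
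\par
\noindent{\bf 2020 MSC:} 74M20, 74M15, 74H10, 35L86, 35B25
}

\tableofcontents

\section{Introduction}

We study the behaviour for small $\eps>0$ of the dynamic contact problem
\begin{equation}\label{mainprob}
\begin{cases}
\rho\ddot u-\dive(\C\nabla u)=0&\text{in }\Omega_+\cup\Omega_-,\\
(\C\nabla u)\nu\d\mc H^2=\pm\lambda e_3\d x'&\text{on }\partial\Omega_\pm,\\
\lambda\ge0,\quad g+\eta\lambda\ge0,\quad\lambda(g+\eta\lambda)=0&\text{on }\Gamma,\\
u(0)=0,\quad\dot u(0)=-\eps\n.
\end{cases}
\end{equation}
Here $u$ is the displacement of two elastic bodies $\Omega_\pm\subset\R^3$ which touch at the origin, and $-\eps\n$ is a pair of translations with relative speed $\eps$ along the common normal $e_3$. The pressure $\lambda$ acts over a disc $\Gamma$ of the common tangent plane. The gap $g=\phi+\gamma u$ is the sum of the initial gap $\phi$ and of the relative normal displacement $\gamma u$. For $\eta=0$ the third line is the Signorini condition. For $\eta>0$ it is the normal compliance law $\lambda=g^-/\eta$, which is also the usual penalty approximation of that condition. One may think of two billiard balls.

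Two classical predictions concern \eqref{mainprob}. In 1882 Hertz \cite{Hertz} assumed that during a slow collision the bodies remain in static equilibrium near the contact. Their approach $\delta$ then solves $m\ddot\delta=-k\delta_+^{3/2}$, the contact lasts a time $\tau_\eps$ proportional to $\eps^{-1/5}$, and the rebound is perfectly elastic. In 1906 Rayleigh \cite{Rayleigh} inserted Hertz's force into the equation for the fundamental mode of a sphere, and found that the fraction of the energy left in vibration is of order $\eps$. This computation is the traditional argument for Hertz's assumption. It checks consistency, but it takes the contact force as given.

The same is true of Hunter's estimate \cite{Hunter} for a half-space; see \cite[Chapter~11]{Johnson} for an account. The coupled problem has been studied numerically. Gerl and Zippelius \cite{GZ} found agreement with Hertz's theory for slowly colliding discs, whereas Hayakawa and Kuninaka \cite{HK} reported deviations at low speed. For undamped spheres, Murakami and Hayakawa \cite{MH} observed that the coefficient of restitution oscillates with the impact speed, and traced this to a resonance between the contact time and the normal modes. The mathematical literature has concentrated on existence and energy balance, for the scalar wave equation \cite{Kim,LS} or in the presence of viscosity \cite{EJK,Stewart}. To our knowledge, neither prediction has been derived from the equations of undamped elastodynamics.

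We prove both. Theorem~\ref{thm:hertz} gives Hertz's law of motion and Hertz's pressure distribution. Theorem~\ref{thm:rayleigh} identifies the vibration left after the rebound and shows that the coefficient of restitution is
\[
e_\eps=1-\frac{9\pi k^2}{16m}\,\eps\sum_{n\ge1}\frac{c_n^2}{\omega_n^5}\big(1+\sin\omega_n\tau_\eps\big)+o(\eps),
\]
where $\omega_n$ are the frequencies of the free bodies and $c_n$ the normal amplitudes of the modes at the contact point. In particular $(1-e_\eps)/\eps$ has no limit, in accordance with the oscillations seen in \cite{MH}. There are two main difficulties.
\begin{itemize}
\item Nothing damps high frequencies, and the constraint acts on the displacement rather than on the velocity. A relative energy in the sense of \cite{Daf} therefore produces boundary terms with the wrong sign, which are singular at the edge of the contact zone. While this zone grows, we add a multiplier of Morawetz type \cite{Mor} which follows its edge, together with a virial term. (Virial identities play a related role for finite-dimensional adiabatic limits in \cite{Born}.) The relative energy $E$ then satisfies $\dot E\le E/(2t)$, up to small errors. The size of the constant is essential, because the edge is initially supersonic and the resulting error is carried over a very long time. While the zone shrinks, the boundary terms have the good sign.
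\item The contact zone has diameter of order $\eps^{2/5}$, so Hertz's half-space solution has a relative error whose square is about $\eps^{4/5}$. This exceeds the effect to be detected. We construct the next term of the static solution, including the displacement of its free boundary, in a way that preserves the sign conditions used above.
\end{itemize}

Our estimates are uniform for $0\le\eta\le\eps^3$. They apply to all weak solutions with $\eta>0$, which always exist, and to all their limits as $\eta\to0$. For $\eta=0$ they also apply to solutions with $\lambda\in L^2$ and $g\in H^1$. We do not claim that such solutions exist, and we do not treat arbitrary finite-energy solutions of the Signorini problem, for which the multiplier identity is not available.

\subsection{Plan of the paper}
Section~\ref{sec:notation} collects some facts on weakly singular kernels, and Section~\ref{sec:setting} describes the bodies and recalls Hertz's solution. The main results are stated in Section~\ref{sec:results} and illustrated in Section~\ref{sec:examples}. The corrected static solution is built in Section~\ref{sec:static}, and the dynamic analysis is carried out in Section~\ref{sec:dynamic}. Appendix~\ref{app:mult} proves the multiplier identity for weak solutions, and Appendix~\ref{app:disc} solves an integral equation on the disc.

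\section{Notation and preliminaries}\label{sec:notation}

We write $x=(x',x_3)\in\R^2\times\R$ and $f^\pm=f_\pm=\max\{\pm f,0\}$ for real-valued $f$. The disc of radius $R$ centred at $0\in\R^2$ is $B_R$, and $B=B_1$. We set $\ms h(y)=(1-|y|^2)_+^{1/2}$; functions of the form $U/\ms h$ are extended by zero outside $B$. The Dirac mass at $0\in\R^2$ is $\dirac$. Constants $c,C>0$, and those implicit in $\lesssim$ and $\simeq$, depend only on the bodies unless a subscript indicates otherwise.

\subsection{Weakly singular kernels}
We use kernels on open subsets of $\R^2$ of the form
\begin{equation}\label{eq:class}
\mc K(y,\tilde y)=\frac{\ms k(y,r,\theta)}{r}+\ms l(y,\tilde y)\log r,\qquad y-\tilde y=r\theta,\quad\theta\in S^1,
\end{equation}
with $\ms l$ smooth and $\ms k$ smooth up to $r=0$. The kernel of a classical pseudodifferential operator of order $-1$ has this form, by its pseudohomogeneous expansion and Borel's lemma. Conversely, \eqref{eq:class} defines a pseudodifferential operator of order $-1$; see \cite[Chapter~7]{HW}. Let
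\[
\mc X^{1/2}=H^{1/2}\cap C^{0,1/2},\qquad\mc X^{3/2}=H^{3/2}\cap C^{1,1/2}.
\]
Such an operator maps $\mc X^{1/2}_{\rm comp}$ to $\mc X^{3/2}_{\rm loc}$, with bounds depending on finitely many derivatives of $\ms k$ and $\ms l$ (see \cite[Chapters~7 and~13]{Taylor}).

\subsection{Plane waves}
Let $\ms Rp(\theta,s)$ be the integral of $p$ over the line $\{y\cdot\theta=s\}$. If $\mc K_0$ is even, smooth away from $0$ and homogeneous of degree $-1$, polar coordinates centred at $y$ give
\begin{equation}\label{eq:plane}
(\mc K_0*p)(y)=\int_{S^1}\ms m(\theta)\,\ms Rp(\theta,y\cdot\theta)\d\theta,\qquad\ms m(\theta):=\tfrac12\mc K_0(\theta^\perp).
\end{equation}
The Fourier transform of $\mc K_0$ at $\zeta$ is $2\pi\mc K_0(\zeta^\perp)$.

\section{Setting}\label{sec:setting}

\subsection{The bodies}
The following assumptions are in force throughout.
\begin{enumerate}[label=\textup{(H\arabic*)}]
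\item\label{H1} (\textbf{Geometry}) $\Omega_\pm$ are disjoint, bounded, connected open sets with $C^\infty$ boundary. In a cylinder $B_{2r_0}\times(-r_1,r_1)$ they coincide with the sets $\{\pm(x_3-\phi_\pm(x'))>0\}$, where the functions $\phi_\pm\in C_c^\infty(\R^2)$ satisfy $|\phi_\pm|<r_1$ and vanish at $0$ with their gradients.
\item\label{H2} (\textbf{Nondegenerate contact}) $\phi:=\phi_+-\phi_-\ge c|x'|^2$ on $\Gamma:=B_{r_0}$. We set $Q=\nabla^2\phi(0)$.
\item\label{H3} (\textbf{Materials}) On each $\overline{\Omega_\pm}$ the density $\rho>0$ and the elasticity tensor $\C$ are smooth, and $\C$ has the usual symmetries and is positive definite on symmetric matrices.
\item\label{H4} (\textbf{Direct impact}) Both centres of mass lie on the $x_3$-axis.
\end{enumerate}
Let $m_\pm$ be the masses and $m=m_+m_-/(m_++m_-)$. We set $\n=\pm(m/m_\pm)e_3$ in $\Omega_\pm$.

\subsection{Functional framework}
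Let $\Omega=\Omega_+\cup\Omega_-$, $V=H^1(\Omega;\R^3)$ and $H=L^2(\Omega,\rho\d x;\R^3)$. The scalar product and the norm of $H$ are $(\cdot,\cdot)$ and $\|\cdot\|$. We define
\[
\fa(u,w)=\langle Au,w\rangle=\int_\Omega\C\nabla u:\nabla w\d x,\qquad\mc E(w)=\tfrac12\|\dot w\|^2+\tfrac12\fa(w,w),
\]
\[
\gamma u(x')=u_3|_{\Omega_+}(x',\phi_+(x'))-u_3|_{\Omega_-}(x',\phi_-(x')).
\]
Then $\gamma\n=1$ and $\|\n\|^2=m$. The map $\gamma$ is bounded from $V$ to $L^4(\Gamma)$ and from $H^2$ to $W^{1,4}(\Gamma)$. By Korn's inequality, $\fa$ is coercive on the $H$-orthogonal complement of the space $\mc R$ of pairs of infinitesimal rigid motions.

In $\Omega_\pm$ we set
\[
\varrho(x)=|(x',x_3-\phi_\pm(x'))|\simeq|x|,\qquad\pi_\ell=\frac{\ell}{\sqrt{\ell^2+\varrho^2}}.
\]
Over $\Gamma$ we have $\varrho=|x'|$ on both boundaries. For $w\in V$ and $0<\ell\le1$,
\begin{equation}\label{eq:hardy}
\|w/\varrho\|\lesssim\|w\|_V,\qquad\|\pi_\ell\nabla w\|^2+\|\pi_\ell w/\varrho\|^2\lesssim\fa(w,w)+\ell\|w\|^2.
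\end{equation}
The first bound is Hardy's inequality. For the second, use the first and Korn's inequality on the part of $w$ orthogonal to $\mc R$, and use $\|\pi_\ell/\varrho\|^2\lesssim\ell$ on the rigid part.

\subsection{Normal modes and compliance}
Let $\varphi_n$ be an orthonormal basis of $\mc R^\perp$ with $A\varphi_n=\omega_n^2\varphi_n$ and $0<\omega_1\le\omega_2\le\dots$, and let $c_n=\gamma\varphi_n(0)$. If $\psi$ is a combination of modes with $\omega_n\le\omega$, elliptic regularity and Agmon's inequality give
\begin{equation}\label{eq:bern}
\|\nabla^j\psi\|_\infty\lesssim\omega^{j+3/2}\|\psi\|\quad(j\le2),\qquad\text{and hence}\qquad\sum_{\omega_n\le\omega}c_n^2\lesssim\omega^3.
\end{equation}
For a pressure $\lambda$, we define $\Pi\lambda\in\mc R$ by $(\Pi\lambda,\psi)=\langle\lambda,\gamma\psi\rangle$ for $\psi\in\mc R$. We also set
\[
G\lambda=\sum_n\omega_n^{-2}\langle\lambda,\gamma\varphi_n\rangle\varphi_n,\qquad\text{so that}\qquad AG\lambda=\gamma^*\lambda-\Pi\lambda.
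\]
By elliptic regularity and duality, $G$ is bounded from $W^{1,4}(\Gamma)^*$ to $H$, from $L^{4/3}(\Gamma)$ to $V$, and from $W_0^{1,4/3}(\Gamma)$ to $H^2$. For $\psi\in\mc R$ the function $\gamma\psi$ is affine, and $\gamma\psi(0)=(\psi,\n)/m$ by \ref{H4}. Therefore
\begin{equation}\label{eq:Pi}
\Big\|\Pi\lambda-\frac{\n}{m}\int_\Gamma\lambda\Big\|\lesssim\Big|\int_\Gamma x'\lambda\Big|.
\end{equation}

The traction problem is a regular elliptic boundary value problem. Hence the \emph{compliance operator} $K:=\gamma G$ is a classical pseudodifferential operator of order $-1$ near $\overline\Gamma$ (see \cite[Chapter~XX]{Hor}). Its kernel $\mc K$ is real and symmetric and has the form \eqref{eq:class}. By symmetry, $\ms k(x',0,\cdot)$ is even. Since $\langle\lambda,K\lambda\rangle=\fa(G\lambda,G\lambda)$ controls $\|\lambda\|_{H^{-1/2}}^2$ up to the finite-rank term $\|\Pi\lambda\|^2$, the principal symbol is positive. Thus
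\[
\mc K_0(r\theta):=\ms k(0,0,\theta)/r
\]
is even and positive.

\subsection{Hertz's solution}
The next lemma is due to Hertz \cite{Hertz} and, for anisotropic materials, to Willis \cite{Willis66}; see \cite{Frank} for related results in potential theory. We recall the proof because we need its formulas.

\begin{lemma}\label{lem:hertz}
There are a symmetric positive definite matrix $S$ and a number $\Delta_0>0$ such that the probability density
\[
p_S(x')=\frac{3}{2\pi\sqrt{\det S}}\,(1-S^{-1}x'\cdot x')_+^{1/2}
\]
satisfies $\mc K_0*p_S+\frac12Qx'\cdot x'\ge\Delta_0$, with equality on its support.
\end{lemma}

\begin{proof}
Let $|\theta|_S=(S\theta\cdot\theta)^{1/2}$, and let $\ms m>0$ be as in \eqref{eq:plane}. The function
\[
S\mapsto3\int_{S^1}\ms m\,|\theta|_S^{-1}\d\theta+Q:S
\]
is strictly convex on the cone of positive definite matrices, and it diverges at the boundary of the cone and at infinity. Its minimizer satisfies $Q=\frac32\int\ms m\,|\theta|_S^{-3}\,\theta\otimes\theta\d\theta$. We have $\ms Rp_S(\theta,s)=\frac34|\theta|_S^{-1}(1-s^2/|\theta|_S^2)_+$. With $\Delta_0=\frac34\int\ms m\,|\theta|_S^{-1}\d\theta$, formula \eqref{eq:plane} gives
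\begin{equation}\label{eq:hertzgap}
\mc K_0*p_S+\tfrac12Qx'\cdot x'-\Delta_0=\frac34\int_{S^1}\frac{\ms m}{|\theta|_S}\Big(\frac{(x'\cdot\theta)^2}{|\theta|_S^2}-1\Big)_+\d\theta.
\end{equation}
The right-hand side is nonnegative and vanishes on the support of $p_S$.
\end{proof}

By scaling, Hertz's pressure at the approach $\xi>0$ is
\[
\lambda^{\rm H}_\xi=\alpha\,p_S(\cdot/\alpha),\qquad\alpha=(\xi/\Delta_0)^{1/2}.
\]
Its resultant is $k\xi^{3/2}$, where $k:=\Delta_0^{-3/2}$. We set $\lambda^{\rm H}_\xi=0$ for $\xi\le0$. From now on $\xi$ denotes the solution of
\begin{equation}\label{eq:hertzode}
m\ddot\xi=-k\xi_+^{3/2},\qquad\xi(s)=s\quad\text{for }s\le0.
\end{equation}
Its positive zero is $T=2(5m/4k)^{2/5}\int_0^1(1-s^{5/2})^{-1/2}\d s$, and \emph{Hertz's contact time} is $\tau_\eps:=T\eps^{-1/5}$.

\section{Collisions and their asymptotics}\label{sec:results}

\subsection{Definition of solutions}
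We set $j(g)=(g^-)^2/(2\eta)$ if $\eta>0$, and $j=0$ if $\eta=0$.

\begin{defi}[\textbf{Solutions}]\label{def:sol}
A pair $(u,\lambda)$ is a \emph{solution} to \eqref{mainprob} if:
\begin{itemize}
\item $u\in L^\infty_{\rm loc}(\R;V)\cap W^{1,\infty}_{\rm loc}(\R;H)$ and $\lambda\in L^2_{\rm loc}(\R;L^2(\Gamma))$;
\item $u(t)=-\eps t\n$ for $t\le0$, and $\ddot u+Au=\gamma^*\lambda$ in $V^*$;
\item the gap $g=\phi+\gamma u$ satisfies the third line of \eqref{mainprob} almost everywhere;
\item in the case $\eta=0$, also $g\in H^1(I\times\Gamma)$ for every bounded interval $I$.
\end{itemize}
\end{defi}

For $\eta>0$ this is the ordinary notion of weak solution. Such solutions exist by the Galerkin method, since the energy is bounded and $\gamma\colon V\to L^2(\Gamma)$ is compact. Uniqueness will play no role. Lemma~\ref{lem:mult}, applied with $\bar u=0$, $\bar\lambda=0$ and $Z=0$, shows that every solution satisfies
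\begin{equation}\label{eq:energy}
\mc E(u)+\int_\Gamma j(g)=\frac m2\eps^2\qquad\text{for a.e. }t.
\end{equation}
The \emph{approach} of the centres of mass is $\delta_\eps:=-(u,\n)/m$. It satisfies $m\ddot\delta_\eps=-\int_\Gamma\lambda$, so it is concave and of class $C^1$. The \emph{coefficient of restitution} is
\[
e_\eps:=-\eps^{-1}\lim_{t\to+\infty}\dot\delta_\eps(t).
\]

\subsection{Statement of the main results}
In both theorems $\eps$ is smaller than a constant depending only on the bodies, $0\le\eta\le\eps^3$, and $(u,\lambda)$ is any solution to \eqref{mainprob}. The proofs are given in Section~\ref{sec:dynamic}.

\begin{thm}[\textbf{Hertz's law}]\label{thm:hertz}
Assume \ref{H1}--\ref{H4}. Then
\[
\sup_{t\in\R}\big|\eps^{-1}\dot\delta_\eps(t)-\dot\xi(\eps^{1/5}t)\big|\le C\eps^{1/3}.
\]
Moreover, as $\eps\to0$, the rescaled pressures $\eps^{-2/5}\lambda(\eps^{-1/5}s,\eps^{2/5}y)$, extended by zero, converge to $\lambda^{\rm H}_{\xi(s)}(y)$ narrowly as measures on $\R\times\R^2$.
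\end{thm}

For the next statement we introduce
\begin{gather*}
\mc L(\tau):=\frac{9\pi k^2}{16m}\sum_{n\ge1}\frac{c_n^2}{\omega_n^5}\,(1+\sin\omega_n\tau),\\
\mc V_\eps(t):=-\frac{3\sqrt\pi}{2}\,k\sum_{n\ge1}\frac{c_n}{\omega_n^{7/2}}\cos\Big(\frac{\omega_n\tau_\eps}{2}-\frac\pi4\Big)\sin\Big(\omega_n\Big(t-\frac{\tau_\eps}2\Big)\Big)\varphi_n.
\end{gather*}
By \eqref{eq:bern} both series converge, and $\mc V_\eps$ is a free vibration with energy $\mc E(\mc V_\eps)=m\mc L(\tau_\eps)$.

\begin{thm}[\textbf{Rayleigh's law}]\label{thm:rayleigh}
Assume \ref{H1}--\ref{H4}. For a.e.\ $t\ge\tau_\eps+1$,
\begin{gather}
\mc E\big(u+\delta_\eps\n-\eps^{3/2}\mc V_\eps\big)(t)\le C\eps^{3+1/25},\label{eq:R1}\\
\big|\eps^{-1}\dot\delta_\eps(t)+1-\eps\mc L(\tau_\eps)\big|\le C\eps^{1+1/50}.\label{eq:R2}
\end{gather}
In particular $e_\eps=1-\eps\mc L(\tau_\eps)+O(\eps^{1+1/50})$.
\end{thm}

\begin{rmk}[\textbf{Vanishing compliance}]
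Fix $\eps$ and let $\eta\to0$. By \eqref{eq:energy}, solutions converge weakly$^*$ along subsequences, locally in time. Any limit satisfies $g\ge0$ and solves the equation of motion with a nonnegative measure $\lambda$. All our estimates are uniform in $\eta$ and are preserved by this convergence. Both theorems therefore hold for every such limit. We have not tried to optimize the exponents in the errors or in the condition $\eta\le\eps^3$.
\end{rmk}

\section{Examples and applications}\label{sec:examples}

\subsection{Isotropic balls}
Consider homogeneous isotropic balls with radii $R_\pm$, Young moduli $E_\pm$ and Poisson ratios $\nu_\pm$. Put
\[
\frac1{R_*}=\frac1{R_+}+\frac1{R_-},\qquad\frac1{E_*}=\frac{1-\nu_+^2}{E_+}+\frac{1-\nu_-^2}{E_-}.
\]
Then $Q=\mathrm{Id}/R_*$, and $\mc K_0(x')=1/(\pi E_*|x'|)$ is Boussinesq's kernel. Lemma~\ref{lem:hertz} gives $S=(3R_*/4E_*)^{2/3}\mathrm{Id}$ and the familiar stiffness $k=\frac43E_*\sqrt{R_*}$. Only the axisymmetric spheroidal modes contribute to $\mc L$. The fundamental one is the mode considered in \cite{Rayleigh}.

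\subsection{Rigid obstacles}
The body $\Omega_-$ may be replaced by a fixed rigid obstacle bounded by the graph of $\phi_-$. One takes $\Omega=\Omega_+$, $m=m_+$ and $\n=e_3$, and drops the second term in $\gamma$. Statements and proofs are unchanged.

\subsection{Oscillation of the coefficient of restitution}

\begin{cor}
For any choice of solutions with $0\le\eta\le\eps^3$, the set of limit points of $(1-e_\eps)/\eps$ as $\eps\to0$ is the nondegenerate interval $[\inf\mc L,\sup\mc L]$.
\end{cor}

\begin{proof}
The function $\mc L$ is almost periodic, so its limit points at $+\infty$ fill the closure of its range. Some $c_n$ is nonzero, since otherwise $G\dirac=0$, contradicting $\mc K_0>0$. The coefficients of $\mc L$ are nonnegative, so $\mc L$ is not constant. The claim now follows from Theorem~\ref{thm:rayleigh}.
\end{proof}

\section{The corrected static solution}\label{sec:static}

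In this section $a>0$ is a small parameter which measures the size of the contact zone. We write $\D=a\partial_a$, $L=S^{1/2}$ and $\ms l_0=\ms l(0,0)$, and we fix $\Theta\in C_c^\infty(B_3;[0,1])$ with $\Theta=1$ on $B_2$. Given $Y\in C_c^\infty(B_2;\R^2)$, we set
\begin{gather*}
\Phi_a(y)=aL(y+aY(y)),\qquad\Delta(a)=\Delta_0a^2+\ms l_0a^3\log a,\\
T'_a(x')=(\D\Phi_a)(\Phi_a^{-1}x')=x'+a^2LY(\Phi_a^{-1}x').
\end{gather*}
Thus $T_a'$ is the velocity of the deformations $\Phi_a$ with respect to $\log a$.

\begin{prop}\label{prop:static}
There exist $Y$ as above and, for small $a$, functions $\lambda_a\ge0$, $g_a\ge0$ and $r_a$ on $\Gamma$ with
\begin{equation}\label{eq:static}
\phi-\Delta(a)+K\lambda_a=g_a+r_a
\end{equation}
and with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{sa} $\{\lambda_a>0\}=\Phi_a(B)$, $g_a=0$ on $\Phi_a(B)$, and $g_a\ge c|x'|^2$ outside $\Phi_a(B_2)$.
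\item\label{sb} $\D\lambda_a\ge0$ and $\D\lambda_a+\dive(\lambda_aT_a')\le(3+Ca)\lambda_a$.
\item\label{sc} $-Ca^2\le\D g_a\le0$. For every $M$, we have $\D g_a+T_a'\cdot\nabla g_a\ge0$ on $B_{Ma}$ if $a\le a_0(M)$.
\item\label{sd} $r_a=a^2\hat r_a\circ\Phi_a^{-1}$, where $\hat r_a$ is supported in $B_3$ and $\|\D^j\hat r_a\|_{H^{3/2}}\lesssim a^{3/2}$ for $j\le2$.
\item\label{se} For $j\le2$ we have $\D^j\lambda_a=a\,\mu_{j,a}(\cdot/a)$, where the $\mu_{j,a}$ are supported in a fixed disc and bounded in $W^{1-j,q}(\R^2)$ for each $q\in(1,2)$. Moreover $\mu_{0,a}\to p_S$ uniformly, $\int\lambda_a=a^3(1+F_1a)$ for a constant $F_1$, and $|\int x'\lambda_a|\lesssim a^5$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: expansion of the compliance.} If $\lambda=a^3(\Phi_a)_\#p$, where $\#$ denotes the push-forward of densities, then $(K\lambda)\circ\Phi_a=a^2K_ap$, and $K_a$ has the kernel $a\mc K(\Phi_ay,\Phi_a\tilde y)$. For $y-\tilde y=r\theta$ we have $\Phi_ay-\Phi_a\tilde y=ar\,\Sigma\theta$, with an invertible matrix $\Sigma=L+O(a)$ that is smooth in $(a,y,\tilde y)$. So the kernel of $K_a$ is
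\[
\frac{\ms k\big(\Phi_ay,\,ar|\Sigma\theta|,\,\Sigma\theta/|\Sigma\theta|\big)}{r|\Sigma\theta|}+a\,\ms l(\Phi_ay,\Phi_a\tilde y)\big(\log a+\log r+\log|\Sigma\theta|\big).
\]
Apart from the factor $\log a$, all coefficients are smooth up to $a=0$. Taylor's formula gives
\begin{equation}\label{eq:Kexp}
K_ap=K^0p+\ms l_0\,a\log a\int p+a(K^1+K^Y)p+O(a^2\log a).
\end{equation}
The remainder and its $\D$-derivatives are $O_M(a^2\log a)$ in $\mc X^{3/2}(B_M)$, for every $M$, when $p$ is bounded in $\mc X^{1/2}$ and supported in $\overline B$.

Here $K^0$ is the convolution with $\mc K^0:=\mc K_0(L\,\cdot)$. The operator $K^Y$ has the kernel $(Y(y)-Y(\tilde y))\cdot\nabla\mc K^0(y-\tilde y)$, that is,
\begin{equation}\label{eq:KY}
K^Yp=Y\cdot\nabla K^0p-K^0\dive(Yp).
\end{equation}
The operator $K^1$ does not depend on $Y$. Its kernel has the form $y\cdot\mathbf k(y-\tilde y)+\ms k_1(\theta)+\ms l_0\log r$, where $\mathbf k$ is even and homogeneous of degree $-1$. This kernel is symmetric, because $\mc K$ is. It therefore equals its symmetrization
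\begin{equation}\label{eq:K1}
\tfrac12(y+\tilde y)\cdot\mathbf k(y-\tilde y)+\ms k_1^{\rm even}(\theta)+\ms l_0\log r.
\end{equation}

\emph{Step 2: the leading term.} Let $p^0=\frac3{2\pi}\ms h$, so that $L_\#p^0=p_S$, and let $g^0=K^0p^0+\frac12QLy\cdot Ly-\Delta_0$. By Lemma~\ref{lem:hertz}, $g^0$ vanishes in $B$. Let $\ms m^0>0$ be the weight of $\mc K^0$ in \eqref{eq:plane}. Since $\ms Rp^0=\frac34(1-s^2)_+$, we find as in \eqref{eq:hertzgap} that
\[
g^0=\frac34\int_{S^1}\ms m^0\big((y\cdot\theta)^2-1\big)_+\d\theta,\qquad y\cdot\nabla g^0-2g^0=\frac32\int_{\{|y\cdot\theta|>1\}}\ms m^0\d\theta.
\]
Writing $d=(|y|-1)_+$, we deduce that on bounded sets
\begin{equation}\label{eq:g0}
g^0\simeq d^{3/2},\qquad|\nabla g^0|\lesssim d^{1/2},\qquad y\cdot\nabla g^0-2g^0\simeq d^{1/2}.
\end{equation}

\emph{Step 3: the corrector.} Let $\phi_3$ be the cubic term in the Taylor expansion of $\phi$. By Lemma~\ref{lem:disc} there is a Lipschitz function $U$ on $\overline B$, with smooth restriction to $S^1$, such that
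\[
K^0(U/\ms h)=-K^1p^0-\phi_3(L\,\cdot)\qquad\text{in }B.
\]
We choose $Y$ so that $\frac3{2\pi}Y\cdot y=U$ on $S^1$, and we define
\[
p^1:=\frac U{\ms h}+\dive(Yp^0)=\frac{U-\frac3{2\pi}Y\cdot y}{\ms h}+p^0\dive Y.
\]
The last numerator is Lipschitz and vanishes on $S^1$. Hence $|p^1|\lesssim\ms h$ and $|\nabla p^1|\lesssim1/\ms h$ in $B$. In particular $p^1\in\mc X^{1/2}\cap W^{1,q}$ for $q<2$. Therefore
\[
g^1:=K^0p^1+(K^1+K^Y)p^0+\phi_3(Ly)+QLy\cdot LY
\]
belongs to $\mc X^{3/2}_{\rm loc}$. By \eqref{eq:KY},
\[
g^1=K^0(U/\ms h)+K^1p^0+\phi_3(Ly)+Y\cdot\nabla g^0,
\]
which vanishes in $B$. It follows that $|g^1|\lesssim d^{3/2}$ and $|\nabla g^1|\lesssim d^{1/2}$ on bounded sets.

We set $p_a=p^0+ap^1$ and $\lambda_a=a^3(\Phi_a)_\#p_a$. By \eqref{eq:Kexp},
\[
a^{-2}\big(\phi-\Delta(a)+K\lambda_a\big)\circ\Phi_a=g^0+ag^1+\ms r_a,\qquad\|\D^j\ms r_a\|_{\mc X^{3/2}(B_M)}\le C_Ma^2|\log a|\quad(j\le2).
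\]
We take $\hat r_a=\Theta\ms r_a$, which gives \ref{sd}, and define $g_a$ by \eqref{eq:static}.

\emph{Step 4: the pressure.} Let $V_a=(\nabla\Phi_a)^{-1}\D\Phi_a$, which equals $y+O(a)$ with all its derivatives. Then
\begin{gather*}
\D\lambda_a+\dive(\lambda_aT_a')=a^3(\Phi_a)_\#(3p_a+ap^1),\\
\D\lambda_a=a^3(\Phi_a)_\#\big(3p_a+ap^1-\dive(p_aV_a)\big).
\end{gather*}
Since $3p^0-\dive(yp^0)=3/(2\pi\ms h)$, the last bracket equals $(\frac3{2\pi}+O(a))/\ms h$. This proves \ref{sb}. In the same way each application of $\D$ costs one derivative of $p_a$. Together with $\int p^0=1$ and $\int yp^0=0$, this gives \ref{se}.

\emph{Step 5: the gap.} On $B_M$ we have $\tilde g_a:=a^{-2}g_a\circ\Phi_a=g^0+ag^1+(1-\Theta)\ms r_a$. Hence
\[
|\tilde g_a-g^0|+|\D\tilde g_a|\le C_Ma\,d^{3/2},\qquad|\nabla(\tilde g_a-g^0)|\le C_Ma\,d^{1/2}.
\]
It follows that
\begin{align*}
a^{-2}(\D g_a+T_a'\cdot\nabla g_a)\circ\Phi_a&=2\tilde g_a+\D\tilde g_a=2g^0+O_M(a\,d^{3/2}),\\
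a^{-2}(\D g_a)\circ\Phi_a&=2g^0-y\cdot\nabla g^0+O_M(a\,d^{1/2}).
\end{align*}
By \eqref{eq:g0}, the assertions on $g_a$ hold on $\Phi_a(B_M)$ for each fixed $M$ and small $a$.

Now let $M_1$ be a large constant and $|x'|\ge M_1a$. There $r_a=0$, and by \ref{se} and \eqref{eq:class} we have $|K\lambda_a|+|K\D\lambda_a|\lesssim a^3/|x'|\le a^2/M_1$. Since $\D\Delta=(2\Delta_0+o(1))a^2$, \eqref{eq:static} and \ref{H2} give $-Ca^2\le\D g_a\le0$ and $g_a\ge c|x'|^2$. This completes the proof of \ref{sa} and \ref{sc}.
\end{proof}

\section{The slow impact limit of the dynamic problem}\label{sec:dynamic}

We now prove Theorems~\ref{thm:hertz} and~\ref{thm:rayleigh}. An approximate motion is built in Section~\ref{sub:approx}. It is compared with the solution near the onset of the contact in Section~\ref{sub:onset}, and during the contact in Section~\ref{sub:relative}. The rebound is treated in Section~\ref{sub:end}.

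\subsection{The approximate motion}\label{sub:approx}

Define $F(\Delta(a))=\int\lambda_a$ for small $a>0$, and $F=0$ on $(-\infty,0]$. By Proposition~\ref{prop:static}\,\ref{se},
\begin{equation}\label{eq:F}
\big|\partial_\delta^j\big(F(\delta)-k\delta^{3/2}\big)\big|\lesssim\delta^{2-j}|\log\delta|\qquad(j\le3).
\end{equation}
Let $\delta$ solve $m\ddot\delta=-F(\delta)$, with $\delta(t)=\eps t$ for $t\le0$. Let $\tau$ be its positive zero, and set
\[
P(t)=F(\delta(t)),\qquad\sigma(t)=\frac1{\min\{t,\tau-t\}}\quad(0<t<\tau).
\]

\begin{lemma}\label{lem:ode}
We have
\[
|\tau-\tau_\eps|\lesssim\eps^{2/15},\qquad\sup_t\big|\eps^{-1}\dot\delta(t)-\dot\xi(\eps^{1/5}t)\big|\lesssim\eps^{1/3}.
\]
On $(0,\tau)$,
\begin{equation}\label{eq:P}
\delta\simeq\eps/\sigma,\qquad|\dot\delta|\le\eps,\qquad|\ddot\delta|\lesssim\eps\sigma,\qquad|\ddot P|+\sigma^{-1}|\dddot P|\lesssim\eps^{3/2}\sigma^{1/2}.
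\end{equation}
Uniformly for $\omega\ge\omega_1$ and $t\ge0$,
\begin{gather}
\Big|\int_0^te^{-i\omega s}\ddot P\d s\Big|\lesssim\eps^{3/2}\omega^{-1/2},\label{eq:osc1}\\
\int_0^\tau e^{-i\omega s}\ddot P\d s=\frac{3\sqrt\pi}2\,k\,\eps^{3/2}\omega^{-1/2}e^{-i\omega\tau/2}\Big(\cos\Big(\frac{\omega\tau}2-\frac\pi4\Big)+O(\eps^{1/10})\Big).\label{eq:osc2}
\end{gather}
\end{lemma}

\begin{proof}
Conservation of energy gives $|\dot\delta|\le\eps$ and $\max\delta\simeq\eps^{4/5}$. By \eqref{eq:F}, the function $\eps^{-4/5}\delta(\eps^{-1/5}s)$ solves \eqref{eq:hertzode} up to an error $O(\eps^{1/3})$. The first two assertions follow from Gr\"onwall's lemma, since $\dot\xi(T)=-1$ and both functions are affine after their positive zero.

The function $\delta$ is concave and symmetric about $\tau/2$, and $\tau\simeq\eps^{-1/5}$. This gives the bounds on $\delta$. On $(0,\tau/2)$ we also have $\dot\delta=\eps(1+O((t/\tau)^{5/2}))$. Differentiating $F(\delta)$ and using \eqref{eq:F}, we obtain on that interval
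\[
\ddot P=\tfrac34k\eps^{3/2}t^{-1/2}+P_1,\qquad|P_1|+t|\dot P_1|\lesssim\eps^{3/2}t^{-1/2}\big(\eps^{1/3}+(t/\tau)^{5/2}\big).
\]
By symmetry this proves \eqref{eq:P}.

To estimate the oscillatory integrals, we bound the integrand in absolute value within distance $1/\omega$ of $0$ and $\tau$, and integrate by parts once elsewhere. This gives \eqref{eq:osc1}. It also shows that the contribution of $P_1$, and the error made by extending the integral of $\eps^{3/2}t^{-1/2}$ to $(0,\infty)$, are $O(\eps^{3/2}(\eps^{1/3}\omega^{-1/2}+\omega^{-1}\tau^{-1/2}))$. Finally $\int_0^\infty e^{-i\omega s}s^{-1/2}\d s=\sqrt{\pi/\omega}\,e^{-i\pi/4}$. Adding the symmetric contribution of $(\tau/2,\tau)$ gives \eqref{eq:osc2}.
\end{proof}

We fix the following quantities:
\[
\Lambda=\eps^{-1/10},\qquad t_0=\eps^{2/5},\qquad I=(t_0,\tau-t_0),\qquad N(t)=\eps^{63/40}t^{1/4}.
\]
We split $G\dirac=\sum c_n\omega_n^{-2}\varphi_n$ as $G^\le+G^>$, according to whether $\omega_n\le\Lambda$ or $\omega_n>\Lambda$. The vibration of the low modes is
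\begin{equation}\label{eq:v}
v(t)=-\sum_{\omega_n\le\Lambda}\frac{c_n}{\omega_n^3}\Big(\int_0^t\sin(\omega_n(t-s))\ddot P(s)\d s\Big)\varphi_n,\qquad\ddot v+Av=-\ddot P\,G^\le.
\end{equation}
By \eqref{eq:osc1} and \eqref{eq:bern}, the part of $\partial_t^iv$ with $\omega\le\omega_n<2\omega$ has norm $O(\eps^{3/2}\omega^{i-2})$ for $i=0,1$, and $O(\eps^{3/2}+|\ddot P|\omega^{-1/2})$ for $i=2$. We apply \eqref{eq:bern} again, sum over dyadic $\omega$, and use $\sigma\gtrsim\eps^{1/5}$. The result is
\begin{equation}\label{eq:vb}
\begin{gathered}
\|v\|_\infty\lesssim\eps^{3/2},\qquad\|\dot v\|_\infty+\|\nabla v\|_\infty+\|\nabla\dot v\|_\infty+\|\nabla^2v\|_\infty\lesssim\eps^{27/20},\\
\|\ddot v\|_\infty+\eps^{1/10}\|\nabla\ddot v\|_\infty\lesssim\eps^{23/20}\sigma\quad\text{on }(0,\tau).
\end{gathered}
\end{equation}

Let $z(t)=\gamma v(t)(0)$. On $I$ we have $|z|\lesssim\eps^{1/10}\delta$, so we may define $a=a(t)$ and $\beta=\beta(t)$ by
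\[
\Delta(a)=\delta-z,\qquad\beta=\dot a/a.
\]
On $I$ these satisfy
\begin{equation}\label{eq:a}
\eps^{1/5}\lesssim\sigma\le\eps^{-2/5},\qquad a^2\simeq\eps/\sigma,\qquad\sigma a\lesssim\eps^{3/10}.
\end{equation}
Differentiating the definition of $a$ and using \eqref{eq:P} and \eqref{eq:vb}, we find $\beta=\dot\delta/(2\delta)+o(1)\sigma$ and $|\dot\beta|\lesssim\sigma^2$. Here $o(1)\to0$ uniformly as $\eps\to0$. By concavity $t\dot\delta\le\delta$, so
\begin{equation}\label{eq:beta}
|\beta|\lesssim\sigma,\qquad|\dot\beta|\lesssim\sigma^2,\qquad\beta^+\le\frac1{2t}+o(1)\sigma.
\end{equation}
A comparison of exponents in \eqref{eq:a} shows that on $I$
\begin{equation}\label{eq:N}
\eps a^{3/2}+\eps^{23/20}a+\eps^{67/40}\lesssim\eps^{63/40}\sigma^{-1/4}\le N,\qquad\eps^{12/5}a^2\lesssim N^2.
\end{equation}

On $I$ the approximate motion is
\[
\bar\lambda=\lambda_{a(t)},\qquad\bar u=-\delta\n+G\bar\lambda+v.
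\]
By Proposition~\ref{prop:static}\,\ref{se} and the mapping properties of $G$, we have $\bar u\in H^2(I\times\Omega)$ and $\bar\lambda\in W^{1,3/2}(I\times\Gamma)$.

\begin{lemma}[\textbf{Residual in the equation}]\label{lem:res}
On $I$ we have $\ddot{\bar u}+A\bar u=\gamma^*\bar\lambda+f$. Here $f=f_0+f_1$, with $f_1\perp\mc R$ and
\[
\|f_0\|+\|A^{-1/2}\dot f_1\|\lesssim\sigma N,\qquad\|A^{-1/2}f_1\|\lesssim N,\qquad a\|f_1\|\lesssim\eps^2.
\]
\end{lemma}

\begin{proof}
Let $\bar P=\int\bar\lambda=F(\delta-z)$. By \eqref{eq:v},
\[
f=\Big(\frac Pm\n-\Pi\bar\lambda\Big)+\partial_t^2G(\bar\lambda-\bar P\dirac)+\partial_t^2(\bar P-P)\,G\dirac+\ddot P\,G^>.
\]
We estimate the four terms in turn.

By \eqref{eq:Pi}, the first has norm at most $C(a|z|+a^5)\lesssim\sigma(\eps^{23/20}a+\eps a^{3/2})$.

For $\psi\in W^{1,4}(\Gamma)$ and $j\le2$, Proposition~\ref{prop:static}\,\ref{se} with $q=4/3$ and Morrey's inequality give
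\[
|\langle\D^j\lambda_a,\psi-\psi(0)\rangle|=a^3|\langle\mu_{j,a},\psi(a\,\cdot)-\psi(0)\rangle|\lesssim a^{7/2}\|\nabla\psi\|_{L^4}.
\]
Since $\partial_t^2=\beta^2\D^2+\dot\beta\D$ on functions of $a$, the second term has norm at most $C\sigma^2a^{7/2}\simeq\sigma\eps a^{3/2}$.

By \eqref{eq:F}, \eqref{eq:P} and \eqref{eq:vb}, the third has norm at most
\[
Ca(\sigma^2|z|+\sigma|\dot z|+|\ddot z|)\lesssim\sigma(\eps^{9/5}+\eps^{23/20}a).
\]
By \eqref{eq:N} these three terms are $O(\sigma N)$, and we put them into $f_0$.

For the last term, \eqref{eq:bern} gives $\|G^>\|\lesssim\Lambda^{-1/2}$ and $\|A^{-1/2}G^>\|\lesssim\Lambda^{-3/2}$. Let $\vartheta=\min\{1,\Lambda/\sigma\}$. We set $f_1=\vartheta\ddot PG^>$ and put $(1-\vartheta)\ddot PG^>$ into $f_0$. We have
\[
1-\vartheta\le(\sigma/\Lambda)^{1/4},\qquad\vartheta\le(\Lambda/\sigma)^{3/4},\qquad|\dot\vartheta|\le\sigma\vartheta,\qquad\eps^{3/2}\Lambda^{-3/4}\sigma^{-1/4}\le N.
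\]
Together with \eqref{eq:P}, these inequalities give the stated bounds.
\end{proof}

By \eqref{eq:static}, the gap of $\bar u$ is $\phi+\gamma\bar u=\bar g+r$, where, with $y=\Phi_a^{-1}(x')$,
\begin{equation}\label{eq:gbar}
\bar g=g_a+(1-\Theta(y))(\gamma v-z),\qquad r=r_a+\Theta(y)(\gamma v-z).
\end{equation}
We lift $r$ to the bodies. Let $\ms E\hat r_a\in H^2(\R^3_+)$ be the image of $\hat r_a$ under a fixed bounded linear extension operator, cut off so as to be supported in a fixed bounded set. Let $\Theta_1\in C_c^\infty(\R)$ satisfy $\Theta_1(0)=1$, and let $y_3=(x_3-\phi_+(x'))/a$. We set $R=0$ in $\Omega_-$ and
\[
R=\big[a^2\,\ms E\hat r_a(y,y_3)+\Theta(y)\Theta_1(y_3)(\gamma v-z)\big]e_3\quad\text{in }\Omega_+,
\]
so that $\gamma R=r$.

On the support of $R$, which has volume $O(a^3)$, we have $\partial_t^i\nabla^j(y,y_3)=O(\sigma^ia^{-j})$ for $i+j\le2$, and $|\gamma v-z|\lesssim\eps a$. Also $a^{7/2}\lesssim\eps a$. Hence Proposition~\ref{prop:static}\,\ref{sd} and \eqref{eq:vb} give
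\begin{equation}\label{eq:R}
\|\partial_t^i\nabla^jR\|\lesssim\eps a^{5/2}\sigma^ia^{-j}\quad(i\le1,\ i+j\le2),\qquad\|\ddot R\|\lesssim\eps a^{5/2}(\sigma^2+\sigma).
\end{equation}

Finally, consider the times at which $\sigma\simeq1/t_0$. There $a\simeq\eps^{7/10}$, so
\begin{equation}\label{eq:ends}
\begin{gathered}
\|\bar\lambda\|_{L^{4/3}}+\|G\bar\lambda\|_V\lesssim a^{5/2}\simeq\eps^{7/4},\qquad\|\partial_tG\bar\lambda\|\lesssim\sigma a^3\simeq\eps^{17/10},\\
\int_0^{2t_0}(P+|\ddot P|)\d t=\int_{\tau-2t_0}^\tau(P+|\ddot P|)\d t\lesssim\eps^{17/10}.
\end{gathered}
\end{equation}

\subsection{The onset of the contact}\label{sub:onset}

\begin{lemma}\label{lem:onset}
For a.e.\ $t\in(0,2t_0)$,
\[
\mc E(u+\eps t\n)+\|u+\eps t\n\|_V^2+\int_\Gamma j(g)\lesssim\eps^{7/2}.
\]
\end{lemma}

\begin{proof}
Let $w=u+\eps t\n$, $t_*=2t_0$ and $E_*=\eps\int_0^{t_*}\!\int_\Gamma\lambda$. Lemma~\ref{lem:mult}, with $\bar u=-\eps t\n$, $\bar\lambda=0$ and $Z=0$, gives
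\[
\ddt\Big(\mc E(w)+\int_\Gamma j(g)\Big)=\eps\int_\Gamma\lambda.
\]
Thus $\mc E(w)+\int j(g)\le E_*$ on $(0,t_*)$. Since $w(0)=0$, Korn's inequality gives $\|w\|_V^2\lesssim E_*$ there. It remains to bound $E_*$.

Let $\ell^2=M_*\eps t_*$ with $M_*\ge2$, and test the equation with $\psi=\pi_\ell^2(\ell^2\n-w)$ on $(0,t_*)$. Where $\lambda>0$ we have $g\le0$, that is, $-\gamma w\ge\phi-\eps t$. At such points \ref{H2} gives
\[
\gamma\psi\ge\pi_\ell^2\big(\tfrac12\ell^2+c|x'|^2\big)\gtrsim\ell^2.
\]
Moreover $\|\dot\psi\|\le\|\dot w\|$, and $\ell^{-1}\|\psi\|+\|\nabla\psi\|\lesssim\ell^{5/2}+\|w\|_V$ by \eqref{eq:hardy}. Therefore
\[
M_*t_*E_*=\ell^2\int_0^{t_*}\!\!\int_\Gamma\lambda\lesssim(\dot w,\psi)(t_*)+\int_0^{t_*}\big(\fa(w,\psi)-(\dot w,\dot\psi)\big)\d t\lesssim(\ell+t_*)(E_*+\ell^5),
\]
with constants independent of $M_*$. We fix $M_*$ large. For small $\eps$ we have $\ell\le t_*$, and we conclude that $E_*\lesssim\ell^5\lesssim\eps^{7/2}$.
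\end{proof}

\subsection{The relative energy}\label{sub:relative}

On $I$ we set $w=u-\bar u$ and
\[
E:=\mc E(w)+\eps^{2/5}\|w\|^2+\int_\Gamma\big(j(g)+\bar\lambda g^+\big).
\]
Note that $\|w\|_V\lesssim\eps^{-1/5}\sqrt E$. The following estimate is the core of the proof.

\begin{prop}\label{prop:main}
For a.e.\ $t\in I$ we have $E(t)\lesssim\eps^{3+1/25}$.
\end{prop}

\begin{proof}
Let $\kappa\in(0,\frac12)$ be a small number, to be fixed at the end. Constants which depend on $\kappa$ are written $C_\kappa$, and $\eps$ is taken small in terms of $\kappa$.

\emph{Step 1: the multiplier.} Let $M_0=C_0/\kappa$, where $C_0$ is a large constant. For a suitable $M=M(\kappa)$ there is a smooth function $\chi\colon[0,\infty)\to[0,1]$ with
\[
\chi=1\text{ on }[0,M_0],\qquad\chi=0\text{ on }[M,\infty),\qquad|s\chi'(s)|\le\kappa.
\]
Let $\chi_a=\chi(\varrho/a)$. In $\Omega_\pm$ we define
\begin{gather*}
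T_a(x)=\big(T_a'(x'),\ x_3-\phi_\pm(x')+\nabla\phi_\pm(x')\cdot T'_a(x')\big),\\
Z=\beta^+\chi_aT_a,\qquad b=2\beta^+\chi_a+\kappa\sigma\pi_a.
\end{gather*}
The field $Z$ is admissible in the sense of Appendix~\ref{app:mult}, and its horizontal part on the boundary is $Z'=\beta^+\chi_aT_a'$. We write $\mc M=\partial_t+Z\cdot\nabla+b$ in $\Omega$ and $\mc M=\partial_t+Z'\cdot\nabla+b$ on $\Gamma$.

On $\{\varrho\le Ma\}$ we have $|T_a-x|+|\D T_a|+a|\nabla T_a-\mathrm{Id}|\le C_\kappa a^2$. With \eqref{eq:beta} this gives
\begin{equation}\label{eq:Z}
\begin{gathered}
|\nabla Z-\beta^+\chi_a\mathrm{Id}|+|Z|+\varrho|\nabla b|\le C\kappa\sigma\pi_{Ma},\\
|Z|+\sigma^{-1}|\dot Z|+(a+\varrho)\big(b+\sigma^{-1}|\dot b|\big)+a^2|\nabla b|\le C_\kappa\sigma a.
\end{gathered}
\end{equation}
By \eqref{eq:hardy} and \eqref{eq:a}, it follows that
\begin{equation}\label{eq:small}
\|Z\cdot\nabla w+bw\|+\sigma^{-1}\|\dot Z\cdot\nabla w+\dot bw\|\le C_\kappa\sigma a\,\eps^{-1/5}\sqrt E\le C_\kappa\eps^{1/10}\sqrt E.
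\end{equation}
Let $\Xi=\mc MR$, so that $\gamma\Xi=\mc Mr$. By \eqref{eq:R}, \eqref{eq:Z} and \eqref{eq:N},
\begin{equation}\label{eq:Xi}
a^{-1}\|\Xi\|+\|\nabla\Xi\|+\|\dot\Xi\|\le C_\kappa\sigma\eps a^{3/2}\le C_\kappa\sigma N.
\end{equation}

The function $w$ solves $\ddot w+Aw=\gamma^*(\lambda-\bar\lambda)-f$, and $\gamma w=g-\bar g-r$. We add the identity of Lemma~\ref{lem:mult} to the one obtained by testing this equation with $bw+\Xi$. The boundary terms containing $r$ cancel. We also use $\lambda g=-2j(g)$ and $\bar\lambda\mc M\bar g=0$; the latter holds because $\bar g=0$ on the open set $\{\bar\lambda>0\}$. In this way we find that
\[
\tilde E:=E-\int_\Gamma\bar\lambda g^-+(\dot w,Z\cdot\nabla w+bw+\Xi)+(f_1,w)
\]
satisfies
\begin{equation}\label{eq:id}
\ddt\tilde E=-\mc B+\mc S+\mc F+2\eps^{2/5}(w,\dot w).
\end{equation}
Here, with $\mc B_Z$ as in \eqref{eq:BZ},
\begin{align*}
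\mc B&=\mc B_Z(w)-(\dot w,b\dot w+\dot bw)+\fa(w,bw),\\
\mc S&=\int_\Gamma\big(j(g)(\dive Z'-2b)+\Upsilon g-\lambda\,\mc M\bar g\big),\qquad\Upsilon:=\partial_t\bar\lambda+\dive(\bar\lambda Z')-b\bar\lambda,\\
\mc F&=(\dot w,\dot\Xi)-\fa(w,\Xi)-(f,Z\cdot\nabla w+bw+\Xi)-(f_0,\dot w)+(\dot f_1,w).
\end{align*}

\emph{Step 2: the bulk terms.} Let $\ms e_{\rm k}=\frac12\rho|\dot w|^2$ and $\ms e_{\rm p}=\frac12\C\nabla w:\nabla w$. The principal part of $\mc B$ is
\[
\beta^+\int_\Omega\chi_a\big[(3\ms e_{\rm k}-\ms e_{\rm p})+4(\ms e_{\rm p}-\ms e_{\rm k})\big]=\beta^+\int_\Omega\chi_a(3\ms e_{\rm p}-\ms e_{\rm k})\ge-\beta^+\mc E(w).
\]
The terms with $\dot Z$ and $\dot b$ are bounded by \eqref{eq:small}. By the first line of \eqref{eq:Z} and by \eqref{eq:hardy}, the other terms are at most
\[
C\kappa\sigma\big(\mc E(w)+\|\pi_{Ma}\nabla w\|^2+\|\pi_{Ma}w/\varrho\|^2\big)\le C\kappa\sigma(1+Ma\eps^{-2/5})E.
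\]
We have $\sigma a\eps^{-2/5}\simeq\eps^{1/10}\sigma^{1/2}\gtrsim\eps^{1/5}$. Therefore
\begin{equation}\label{eq:bulk}
-\mc B+2\eps^{2/5}(w,\dot w)\le\beta^+\mc E(w)+\big(C\kappa\sigma+C_\kappa\eps^{1/10}\sigma^{1/2}\big)E.
\end{equation}

\emph{Step 3: the sign of $\mc M\bar g$.} Since $\partial_tg_a=(\beta^+-\beta^-)\D g_a$, Proposition~\ref{prop:static}\,\ref{sc} gives
\begin{align*}
\mc Mg_a&=-\beta^-\D g_a+\beta^+\chi_a(\D g_a+T_a'\cdot\nabla g_a)+\beta^+(1-\chi_a)\D g_a+bg_a\\
&\ge-C\sigma a^2(1-\chi_a)+\kappa\sigma\pi_ag_a.
\end{align*}
On $\Phi_a(B_2)$ we have $\chi_a=1$ and $\bar g=g_a$, so $\mc M\bar g\ge0$. Outside this set $\pi_ag_a\ge ca|x'|$ and $1-\chi_a\le|x'|/(M_0a)$. By \eqref{eq:vb} we also have $|\mc M(\bar g-g_a)|\le C_\kappa\eps\sigma|x'|$ there. Hence
\[
\mc M\bar g\ge\sigma|x'|\big(c\kappa a-Ca/M_0-C_\kappa\eps\big)\ge0,
\]
if $C_0$ is large and $\eps$ is small. Thus $-\int\lambda\mc M\bar g\le0$.

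\emph{Step 4: the other boundary terms.} We have $\dive Z'\le2\beta^+\chi_a+C\kappa\sigma$, so $\dive Z'-2b\le C\kappa\sigma$. On the support of $\bar\lambda$ we have $\chi_a=1$ and $b\ge2\beta^+$. Proposition~\ref{prop:static}\,\ref{sb} then gives
\[
\Upsilon=-\beta^-\D\lambda_a+\beta^+\big(\D\lambda_a+\dive(\lambda_aT_a')\big)-b\lambda_a\le(1+Ca)\beta^+\bar\lambda.
\]

It remains to control the penetration $g^-$. By \eqref{eq:energy} and $\eta\le\eps^3$, we have $\|g^-\|_{L^2}\lesssim\eps^{5/2}$. Also $\|g^-\|_{L^4}\lesssim\|u\|_V\lesssim1$ on $I$. Let $q=100/51$, with conjugate exponent $q'=100/49$. Interpolation gives $\|g^-\|_{L^{q'}}\lesssim\eps^{12/5}$, while Proposition~\ref{prop:static}\,\ref{se} gives $\|\bar\lambda\|_{L^q}+\sigma^{-1}\|\Upsilon\|_{L^q}\lesssim a^2$. By \eqref{eq:N},
\begin{equation}\label{eq:pen}
\int_\Gamma\big(\bar\lambda+\sigma^{-1}|\Upsilon|\big)g^-\lesssim N^2.
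\end{equation}
Combining these bounds with Step~3, we obtain
\begin{equation}\label{eq:bdry}
\mc S\le\beta^+\int_\Gamma\bar\lambda g^++C\kappa\sigma E+C\sigma N^2.
\end{equation}

\emph{Step 5: the residuals.} By Lemma~\ref{lem:res} and \eqref{eq:small},
\[
|(f_1,Z\cdot\nabla w+bw)|\le C_\kappa\sigma\eps^{9/5}\sqrt E\le C_\kappa\sigma N\sqrt E.
\]
By Lemma~\ref{lem:res} and \eqref{eq:Xi},
\[
|(f,\Xi)|\le C_\kappa(a\sigma N+\eps^2)\sigma N\le C_\kappa\sigma N^2.
\]
The other terms of $\mc F$ are at most $C_\kappa\sigma N\sqrt E$; for the last one we use $|(\dot f_1,w)|\le\|A^{-1/2}\dot f_1\|\,\fa(w,w)^{1/2}$. The same estimates and \eqref{eq:pen} control $\tilde E-E$. By Young's inequality,
\begin{equation}\label{eq:force}
\sigma^{-1}|\mc F|+|\tilde E-E|\le\kappa E+C_\kappa N^2.
\end{equation}

\emph{Step 6: conclusion.} Let $\hat E=\tilde E+C_\kappa N^2$, with the constant from \eqref{eq:force}, so that $\hat E\ge(1-\kappa)E$. We insert \eqref{eq:bulk}, \eqref{eq:bdry} and \eqref{eq:force} into \eqref{eq:id}, and use \eqref{eq:beta}. This gives
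\begin{equation}\label{eq:gron}
\ddt\hat E\le\Big(\frac1{2t}+C_1\kappa\sigma+C_\kappa\eps^{1/10}\sigma^{1/2}\Big)\hat E+C_\kappa\sigma N^2\qquad\text{on }I,
\end{equation}
where $C_1$ does not depend on $\kappa$.

For a.e.\ $t\in(t_0,2t_0)$, Lemma~\ref{lem:onset}, \eqref{eq:ends} and the energy estimate for \eqref{eq:v} give $\|\dot w\|+\|w\|_V\lesssim\eps^{17/10}\le N$. Since $\bar\lambda\bar g=0$, at these times we also have
\[
\int_\Gamma\bar\lambda g^+\le\int_\Gamma\bar\lambda\,|\gamma w+r|\lesssim\|\bar\lambda\|_{L^{4/3}}(\|w\|_V+\|R\|_V)\lesssim N^2.
\]
Hence $\hat E\le C_\kappa N^2$ on $(t_0,2t_0)$.

Now $\ddt N^2=N^2/(2t)$, and
\[
\int_I\sigma\d t\le2|\log\eps|,\qquad\int_I\eps^{1/10}\sigma^{1/2}\d t\lesssim1.
\]
Gr\"onwall's lemma, applied to $\hat E/N^2$, yields
\[
\hat E\le C_\kappa|\log\eps|\,\eps^{-2C_1\kappa}N^2\qquad\text{on }I.
\]
Since $N^2\lesssim\eps^{3+1/20}$, it suffices to fix $\kappa$ with $2C_1\kappa<1/100$.
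\end{proof}

\subsection{Proof of Theorems~\ref{thm:hertz} and~\ref{thm:rayleigh}}\label{sub:end}

Let $v_\infty$ be the free vibration obtained by replacing $\int_0^t$ with $\int_0^\tau$ in \eqref{eq:v}, and let $u_\infty=\eps(t-\tau)\n+v_\infty$. By \eqref{eq:ends}, we have $\mc E(\bar u-u_\infty)\lesssim\eps^{17/5}$ on $(\tau-2t_0,\tau-t_0)$. As in \eqref{eq:vb}, $\|\dot v_\infty\|_\infty\lesssim\eps^{27/20}$. Thus $\gamma\dot u_\infty>0$ on $\Gamma$ at all times. Lemma~\ref{lem:mult}, with $\bar u=u_\infty$, $\bar\lambda=0$ and $Z=0$, gives
\[
\ddt\Big(\mc E(u-u_\infty)+\int_\Gamma j(g)\Big)=-\int_\Gamma\lambda\,\gamma\dot u_\infty\le0.
\]
Together with Proposition~\ref{prop:main}, this shows that
\begin{equation}\label{eq:final}
\mc E(u-u_\infty)+\int_\Gamma j(g)\lesssim\eps^{3+1/25}\qquad\text{for a.e. }t\ge\tau-t_0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:hertz}]
We project Lemma~\ref{lem:onset}, Proposition~\ref{prop:main} and \eqref{eq:final} onto $\n$, and use \eqref{eq:ends} near the endpoints. This gives $|\dot\delta_\eps-\dot\delta|\lesssim\eps^{3/2}$ on $\R$. The first assertion follows from Lemma~\ref{lem:ode}.

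For the second, let $\psi\in C_c^\infty((0,T)\times\R^2)$. We test the equation for $w$ with the field which vanishes in $\Omega_-$ and equals
\[
\psi(\eps^{1/5}t,\eps^{-2/5}x')\,\Theta_1\big(\eps^{-2/5}(x_3-\phi_+)\big)e_3\qquad\text{in }\Omega_+.
\]
Its norm is $O(\eps^{3/5})$, and its first derivatives have norm $O(\eps^{1/5})$. On its support $\|f\|\lesssim\eps^{8/5}$. By Proposition~\ref{prop:main},
\[
\Big|\iint(\lambda-\bar\lambda)\,\psi(\eps^{1/5}t,\eps^{-2/5}x')\d x'\d t\Big|\le C_\psi\,\tau\,\eps^{3/2}\eps^{1/5}\le C_\psi\,\eps^{3/2}.
\]
The rescaling in the statement multiplies this integral by $\eps^{-1}$. By Proposition~\ref{prop:static}\,\ref{se} and Lemma~\ref{lem:ode}, the rescaled $\bar\lambda$ converges to $\lambda^{\rm H}_{\xi(s)}$. So the rescaled pressures converge to this limit in distributions on $(0,T)\times\R^2$. They are nonnegative, and their total mass $m(1+e_\eps)$ tends to $2m=\int k\xi_+^{3/2}\d s$, which is the mass of the limit. The convergence is therefore narrow.
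\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rayleigh}]
We compare $v_\infty$ with $\eps^{3/2}\mc V_\eps$ mode by mode. By \eqref{eq:osc2}, the bound $|\tau-\tau_\eps|\lesssim\eps^{2/15}$, and \eqref{eq:bern},
\[
\mc E(v_\infty-\eps^{3/2}\mc V_\eps)\lesssim\eps^3\sum_{\omega_n\le\Lambda}\frac{c_n^2}{\omega_n^5}\big(\eps^{1/5}+\omega_n^2\eps^{4/15}\big)+\eps^3\sum_{\omega_n>\Lambda}\frac{c_n^2}{\omega_n^5}\lesssim\eps^{3+1/5}.
\]
The component of $u-u_\infty$ orthogonal to $\n$ is $u+\delta_\eps\n-v_\infty$, and its energy is at most $\mc E(u-u_\infty)$. Hence \eqref{eq:final} implies \eqref{eq:R1}.

Using \eqref{eq:energy}, \eqref{eq:final} and \eqref{eq:R1}, we find for a.e.\ $t\ge\tau_\eps+1$
\[
\frac m2\eps^2=\frac m2\dot\delta_\eps^2+\mc E(u+\delta_\eps\n)+\int_\Gamma j(g)=\frac m2\dot\delta_\eps^2+m\eps^3\mc L(\tau_\eps)+O(\eps^{3+1/50}).
\]
At these times $\dot\delta_\eps<0$, by Theorem~\ref{thm:hertz}. Taking square roots gives \eqref{eq:R2}.
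\end{proof}

\appendix

\section{A multiplier identity for weak solutions}\label{app:mult}

A field $Z(t,x)$ is called \emph{admissible} if:
\begin{itemize}
\item it is the product of a Lipschitz function of $t$ and a field which is smooth on each $\overline I\times\overline{\Omega_\pm}$;
\item it is tangent to $\partial\Omega$ and supported in a compact subset of $\Gamma\times(-r_1,r_1)$;
\item its horizontal components on the graphs of $\phi_+$ and $\phi_-$ are given by the same field $Z'(t,x')$.
\end{itemize}
With summation over $l$, we set
\begin{equation}\label{eq:BZ}
\begin{aligned}
\mc B_Z(w)=\int_\Omega\Big(&\tfrac12\dive(\rho Z)|\dot w|^2-\rho\dot w\cdot(\dot Z\cdot\nabla w)\\
&+\C\nabla w:(\nabla w\nabla Z)-\tfrac12\partial_l(Z_l\C)\nabla w:\nabla w\Big)\d x.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:mult}
Let $(u,\lambda)$ be a solution in the sense of Definition~\ref{def:sol}, let $I$ be a bounded open interval, and let $Z$ be admissible. Let $\bar u\in H^2(I\times\Omega)$, $\bar\lambda\in W^{1,3/2}(I\times\Gamma)$ and $f\in L^2(I;H)$ satisfy $\ddot{\bar u}+A\bar u=\gamma^*\bar\lambda+f$. Set $w=u-\bar u$ and $\hat g=\phi+\gamma\bar u$. Then, in $\mc D'(I)$,
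\begin{multline*}
\ddt\Big[\mc E(w)+(\dot w,Z\cdot\nabla w)+\int_\Gamma\big(j(g)+\bar\lambda g\big)\Big]+\mc B_Z(w)+(f,\dot w+Z\cdot\nabla w)\\
=\int_\Gamma\Big[j(g)\dive Z'+g\big(\partial_t\bar\lambda+\dive(\bar\lambda Z')\big)-(\lambda-\bar\lambda)(\partial_t+Z'\cdot\nabla)\hat g\Big].
\end{multline*}
\end{lemma}

\begin{proof}
The identity is affine in $Z$, so by mollification in time we may assume that $Z$ is smooth. Fix $\zeta\in C_c^\infty(I)$. Let $X=\zeta(\partial_t+Z\cdot\nabla)$ on $I\times\Omega$ and $X'=\zeta(\partial_t+Z'\cdot\nabla)$ on $I\times\Gamma$. We write $\psi_h$ for the composition of $\psi$ with the flow of $X$, or of $X'$, at time $h$, and we put $\partial^h\psi=(\psi_h-\psi_{-h})/(2h)$. By admissibility, $\gamma(\psi_h)=(\gamma\psi)_h$. Define
\[
\mathfrak b(w,\psi)=\int_I\big(\fa(w,\psi)-(\dot w,\dot\psi)\big)\d t.
\]
The function $\partial^hw$ lies in $H^1(I\times\Omega)$ and has compact support in time. Testing the equation for $w$ with it gives
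\begin{equation}\label{eq:tested}
\mathfrak b(w,\partial^hw)+\int_I(f,\partial^hw)\d t=\int_I\!\int_\Gamma(\lambda-\bar\lambda)\,\partial^h(g-\hat g).
\end{equation}

\emph{The left-hand side.} Let $\mathfrak b_h(\psi,\tilde\psi)=\mathfrak b(\psi_{-h},\tilde\psi_{-h})$. By a change of variables this is a first-order form whose coefficients are smooth in $h$. Since $\mathfrak b$ is symmetric,
\[
\mathfrak b(w,\partial^hw)=\frac1{2h}(\mathfrak b-\mathfrak b_h)(w_h,w).
\]
As $w_h\to w$ in $H^1$, this converges to a quadratic form in $w$ which is continuous on $H^1(I\times\Omega)$. For smooth $w$ the limit is $\mathfrak b(w,Xw)$. Integrating by parts and using the tangency of $Z$, we find that it equals
\[
\int_I\Big(\zeta\,\mc B_Z(w)-\dot\zeta\big[\mc E(w)+(\dot w,Z\cdot\nabla w)\big]\Big)\d t.
\]
By density the same formula gives the limit for every $w\in H^1$. Also $\partial^hw\to Xw$ in $L^2$.

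\emph{The right-hand side.} Since $\hat g\in H^1(I\times\Gamma)$, we have $\partial^h\hat g\to X'\hat g$ in $L^2$. Since $g\in L^3(I\times\Gamma)$, a change of variables gives
\[
\iint\bar\lambda\,\partial^hg\to-\iint g\dive_{t,x'}(\bar\lambda X').
\]
We claim that
\begin{equation}\label{eq:claim}
\iint\lambda\,\partial^hg\to\iint j(g)\dive_{t,x'}X'.
\end{equation}
If $\eta=0$, then $g\in H^1$. The left-hand side tends to $\iint\lambda X'g$, which is zero because $X'g=0$ a.e.\ on $\{g=0\}$.

If $\eta>0$, the trace inequality gives
\[
\|\gamma(u_h-u)\|^2_{L^2(I\times\Gamma)}\lesssim\|u_h-u\|_{L^2(I;H)}\|u_h-u\|_{L^2(I;V)}=o(|h|).
\]
Hence $\|g_h-g\|_{L^2}^2=o(|h|)$. Since $j'$ is Lipschitz and $j'(g)=-\lambda$, Taylor's formula shows that $\lambda\,\partial^hg+\partial^h(j(g))\to0$ in $L^1$. A change of variables now gives \eqref{eq:claim}.

Letting $h\to0$ in \eqref{eq:tested}, we obtain the stated identity tested against $\zeta$.
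\end{proof}

\section{An integral equation on the disc}\label{app:disc}

The polynomial case of the next lemma is Galin's theorem \cite{Galin}, which was extended to anisotropic kernels by Willis \cite{Willis67}. We need in addition a right-hand side that is not smooth up to the boundary. The notation is that of Section~\ref{sec:static}.

\begin{lemma}\label{lem:disc}
Let $K^1$ have the kernel \eqref{eq:K1}, and let $\ms f$ be a polynomial. There is a Lipschitz function $U$ on $\overline B$, with $U|_{S^1}\in C^\infty$, such that $K^0(U/\ms h)=-K^1p^0+\ms f$ in $B$.
\end{lemma}

\begin{proof}
\emph{Step 1: spherical harmonics.} We identify functions on $\overline B$ with functions on $S^2$ that are even in $y_3=\pm\ms h(y)$. Let $\mc H_n$ be the space of spherical harmonics of degree $n$ with this symmetry. The polynomials in $y$ are the finite sums of elements of these spaces. Let $\ms L_n$ be the Legendre polynomials.

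For $U\in\mc H_n$ and $|s|<1$, the line integral $\ms R(U/\ms h)(\theta,s)$ is $\pi$ times the mean of $U$ on the circle $\{y\cdot\theta=s\}\subset S^2$. So it equals $\pi U(\theta)\ms L_n(s)$. By \eqref{eq:plane},
\begin{equation}\label{eq:FH}
K^0(U/\ms h)(y)=\pi\int_{S^1}\ms m^0(\theta)U(\theta)\,\ms L_n(y\cdot\theta)\d\theta\qquad(y\in B),
\end{equation}
and this function belongs to $\mc H_n$. The same formula holds for any smooth even kernel homogeneous of degree $-1$, whatever its sign.

The restrictions of $\mc H_n$ to the equator $S^1$ form the space $\mc T_n$ of trigonometric polynomials with frequencies $n-2l$, $0\le l\le n$. Recall that
\[
\ms L_n(\cos t)=\sum_{l=0}^n\alpha_l\alpha_{n-l}\,e^{i(n-2l)t},\qquad\alpha_l=4^{-l}\binom{2l}{l}\simeq(1+l)^{-1/2}.
\]
By the addition theorem, the normalized harmonic of frequency $n-2l$ has squared modulus $\frac{2n+1}{4\pi}\alpha_l\alpha_{n-l}\ge c$ on $S^1$. Hence
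\begin{equation}\label{eq:restr}
\|U\|_{L^2(S^2)}\lesssim\|U\|_{L^2(S^1)}\qquad\text{for }U\in\mc H_n,\text{ uniformly in }n.
\end{equation}
Since $\ms L_n$ is a multiple of the reproducing kernel, an integral $\int_{S^1}\psi(\theta)\ms L_n(y\cdot\theta)\d\theta$ vanishes identically if and only if $\psi\perp\mc T_n$. As $\ms m^0>0$, the map \eqref{eq:FH} is injective on $\mc H_n$, and so it is bijective. Every polynomial right-hand side therefore has a polynomial solution.

\emph{Step 2: the right-hand side.} We have $p^0=\frac3{2\pi}(1-|y|^2)/\ms h$. By Step~1, the first term of \eqref{eq:K1} contributes a polynomial to $K^1p^0$ in $B$.

Next, $\log|\cos t|=-\log2-\sum_{l\ge1}(-1)^ll^{-1}\cos2lt$. Dividing Fourier coefficients, we find a smooth even function $\ms m^1$ such that
\[
-\ms k_1^{\rm even}(y/|y|)-\ms l_0\log|y|=\int_{S^1}\ms m^1(\theta)\log|y\cdot\theta|\d\theta+\text{const}.
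\]
Thus it suffices to solve the equation with right-hand side $\int_{S^1}\ms m^1(\theta)\,\ms u(y\cdot\theta)\d\theta$, where
\begin{align*}
\ms u(s)&=\frac34\int_{-1}^1(1-t^2)\log|s-t|\d t\\
&=\frac14\sum_\pm(1\mp s)^2(2\pm s)\log(1\mp s)+\text{a polynomial}.
\end{align*}
The function $\ms u$ is even, and it lies in the domain of the square of the Legendre operator on $L^2(-1,1)$. Therefore $\ms u=\sum_{n\text{ even}}\ms u_n\ms L_n$, with $\sum n^7\ms u_n^2<\infty$.

\emph{Step 3: the solution.} For even $n$, let $\psi_n$ be the orthogonal projection of $\ms m^1/\ms m^0$ onto $\mc T_n$ in $L^2(\ms m^0\d\theta)$. The function $\ms m^1/\ms m^0$ is smooth and has only even frequencies. So $\psi_n$ differs from its Fourier partial sum of order $n$ by $O(n^{-\infty})$ in $L^2$. By Bernstein's inequality, the $\psi_n$ are bounded in every $H^l(S^1)$.

Let $U_n\in\mc H_n$ be the function whose restriction to $S^1$ is $\ms u_n\psi_n/\pi$. Then $\pi\ms m^0U_n-\ms u_n\ms m^1\perp\mc T_n$, and \eqref{eq:FH} gives
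\[
K^0(U_n/\ms h)=\ms u_n\int_{S^1}\ms m^1(\theta)\,\ms L_n(y\cdot\theta)\d\theta\qquad\text{in }B.
\]
By \eqref{eq:restr}, the series $U=\sum U_n$ converges in $H^{7/2}(S^2)\subset C^2(S^2)$. Its restriction to $S^1$ is smooth, because $\sum|\ms u_n|<\infty$. By \eqref{eq:plane} the map $U\mapsto K^0(U/\ms h)$ is bounded in the uniform norm, so $U$ solves the equation.

Finally, $U$ is of class $C^2$ and even in $y_3$, so its derivative across the equator is $O(|y_3|)$. It is therefore Lipschitz as a function of $y\in\overline B$.
\end{proof}

\end{document}
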